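\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.4cm]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label=(\alph*),leftmargin=*}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{setting}[theo]{Setting}
\newtheorem{example}[theo]{Example}
\newtheorem{remark}[theo]{Remark}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
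\newcommand{\de}{\coloneqq}
\renewcommand{\d}{\partial}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Symplectic homeomorphisms and multiplicity]{Symplectic homeomorphisms\\ and the multiplicity of hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Zariski's multiplicity question has a positive answer for symplectic homeomorphisms, that is, for uniform limits of symplectic embeddings. This holds in every dimension and for arbitrary, possibly non-isolated, hypersurface singularities. In fact, such homeomorphisms preserve the dimensions of all jet schemes over the singular point, and hence the log canonical threshold and the minimal log discrepancies. The proof compares arcs for the two complex structures by means of Floer planes with a prescribed pole at infinity and a prescribed jet at the origin.
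\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $n\geq 2$. Let $f\colon(\C^n,0)\to(\C,0)$ be a nonzero holomorphic germ, with zero set $V(f)$ and multiplicity $\nu(f)$. Let $\cA_k\cong\C^{nk}$ be the space of polynomial arcs $\gamma(\zeta)=v_1\zeta+\dots+v_k\zeta^k$, where $v_l\in\C^n$. Put
\[
Z_k(f)\de\{\gamma\in\cA_k:\ \ord_{0} (f\circ\gamma)>k\},\qquad c_k(f)\de\codim_{\cA_k}Z_k(f).
\]
The set $Z_k(f)$ is the fiber over the origin of the $k$-th jet scheme of $\{f=0\}$. We have
\begin{equation}\label{eq:mult}
\nu(f)=\min\{k:\ c_k(f)>0\}.
\end{equation}

A homeomorphism between symplectic manifolds is \emph{symplectic} if it is locally a uniform limit of symplectic embeddings. By the Eliashberg--Gromov theorem, this agrees with the usual notion for diffeomorphisms. We call a germ of a homeomorphism $(\C^n,0)\to(\C^n,0)$ symplectic if it is so for some germs of K\"ahler forms on the source and the target. Our main result is the following.

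\begin{theo}\label{theo:main}
Let $f,g\colon(\C^n,0)\to(\C,0)$ be reduced holomorphic germs. Assume that a germ of a symplectic homeomorphism $\Phi\colon(\C^n,0)\to(\C^n,0)$ maps $V(f)$ onto $V(g)$. Then $\nu(f)=\nu(g)$. More generally, $c_k(f)=c_k(g)$ for every $k$.
\end{theo}

The singularities need not be isolated, and $\Phi$ need not be differentiable at any point. The symplectic embeddings which approximate $\Phi$ are not required to respect the hypersurfaces. Without the word ``symplectic'' the equality of multiplicities is false for $n=4$ \cite{OAI2}; see Section \ref{sec:history}.

\begin{cor}\label{cor:lct}
In Theorem \ref{theo:main}, let $f$ and $g$ be polynomials. Then the following hold.
\begin{enumerate}
\item The log canonical thresholds $\lct_0(f)$ and $\lct_0(g)$ are equal.
\item For every $q\geq0$, we have $\mld(0;\C^n,qV(f))=\mld(0;\C^n,qV(g))$.
\item If $n\geq3$ and the singularities are isolated, then $V(f)$ is rational, respectively terminal, if and only if $V(g)$ is.
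\end{enumerate}
\end{cor}

\subsection{Summary of the approach}

McLean \cite{McLean} characterized the multiplicity and the log canonical threshold of an isolated singularity through the Floer cohomology of the iterates of its monodromy. Fern\'andez de Bobadilla and Pe{\l}ka \cite{FP} developed this idea to prove that $\mu$-constant families are equimultiple. Both arguments need a smooth link and a compactly supported monodromy on the Milnor fiber. A non-isolated singularity has neither, and a homeomorphism does not transport them. We therefore work in the ambient space.

Let $\psi$ be a symplectic embedding close to $\Phi$. On $\C^n$ we have the standard complex structure $\imath$, for which $f$ is holomorphic, and the structure $\psi^*\imath$, for which $g\circ\psi$ is. The two zero sets are close to each other, but their tangent planes are unrelated. So we cannot expect one almost complex structure to make both of them holomorphic. What survives is that $f$ and $g\circ\psi$ have the same winding number along every loop which avoids a thin tube around $V(f)$.

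Suppose that $c_k(g)<c_k(f)$. We reach a contradiction in three steps.
\begin{enumerate}[label=\textbf{\arabic*.}]
\item We consider maps $u\colon\C\to\C^n$ which are $\psi^*\imath$-holomorphic near $0$, holomorphic near $\infty$, and solve a Floer equation on a long neck in between. The Hamiltonian vanishes on the tube. The principal part of $u$ at $\infty$ runs through a $c_k(f)$-dimensional family of arcs outside $Z_k(f)$. Hence $f$ winds at most $k$ times along a suitable large loop.
\item An $\Sone$-equivariant degree argument gives such a map whose $k$-jet at $0$ lies in $Z_k(g)$. Hence $g\circ\psi$ winds more than $k$ times along a small loop. The main point is to prevent the solutions from escaping along $V(f)$. For this we use an estimate from potential theory which is insensitive to the singularities.
\item Somewhere in the neck, $u$ is close to a nonconstant periodic orbit, so one of its loops avoids the tube. On this loop the two winding numbers agree. Positivity of intersections with $V(f)$ on its outer side, and with $V(g)$ on its inner side, shows that they do not.
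\end{enumerate}

Several ingredients are borrowed. Holomorphic spheres with a Hamiltonian term on a long neck were introduced by Hofer and Viterbo \cite{HV}. Our condition at infinity is a variant of the linking set of Hofer and Zehnder \cite[Chapter 3]{HZ}. Lemma \ref{lem:positivity} is the integrated maximum principle of Abouzaid and Seidel \cite[Lemma 7.2]{AS}. That arcs should govern the Floer theory of a singularity is the content of \cite[Conjecture 1.5]{BBLN}, which we do not use.

\subsection{Outline}
In Section \ref{sec:prelim} we state a semicontinuity result, Theorem \ref{theo:semi}, and prove three lemmas on the Floer equation. Steps \textbf{1}, \textbf{2} and \textbf{3} occupy Sections \ref{sec:exterior}, \ref{sec:planes} and \ref{sec:semi}. Theorem \ref{theo:main} and Corollary \ref{cor:lct} are deduced in Section \ref{sec:proof}.

\subsection{Earlier work on the invariance of multiplicity}\label{sec:history}

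Zariski \cite{Zariski} asked whether every homeomorphism $(\C^n,V(f))\to(\C^n,V(g))$ preserves the multiplicity. The answer is positive for plane curves, and when one of the germs is smooth \cite{ACampo,Le}. It is positive for families of isolated singularities \cite{FP}. In September 2026, OpenAI announced counterexamples with isolated singularities, first in high dimension \cite{OAI1} and then in $\C^4$ \cite{OAI2}. The problem is now to find out which homeomorphisms do preserve the multiplicity.

This is known for $\mathcal{C}^1$-diffeomorphisms \cite{Ephraim}, and more generally for homeomorphisms which are differentiable at the origin together with their inverses \cite{GL}. For bi-Lipschitz homeomorphisms it was recently proved for $n\leq4$ by Sampaio \cite{Sampaio}. These hypotheses let one pass to tangent cones. A symplectic homeomorphism comes with no such control.

The closest result to ours is McLean's theorem \cite{McLean}: for isolated singularities, the multiplicity and the log canonical threshold are determined by the embedded contact type of the link. Theorem \ref{theo:main} is its counterpart for homeomorphisms and arbitrary singularities. It does not formally contain it, because we ask the approximating maps to be defined on a whole ball. Nor does it imply the main theorem of \cite{FP}: the symplectic triviality of $\mu$-constant families, raised there, is not settled here, even by homeomorphisms.

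On the symplectic side, the action of symplectic homeomorphisms on smooth submanifolds was studied in \cite{HLS,BO}. Buhovsky and Opshtein \cite{BO} showed that symplectic submanifolds of real codimension $4$ can be squeezed, while those of real codimension $2$ cannot. Theorem \ref{theo:main} is a rigidity statement in the latter codimension which concerns the singular points.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
We write $\B_r\subseteq\C^n$ for the closed ball of radius $r$ about the origin, and $d^c\varrho=d\varrho\circ\imath$. If a complex function $h$ has no zeros on a loop $x$, then $\wind(h,x)$ is the winding number of $h\circ x$ about $0$. Until the end of Section \ref{sec:semi} we work in the following setting.

\begin{setting}\label{setting}
Let $\varrho\colon\C^n\to\R$ be a smooth strictly plurisubharmonic function, equal to $|x|^2$ outside a compact set, such that $\frac12|x|^2\leq\varrho\leq2|x|^2$. Put $\lambda=-d^c\varrho$ and $\omega=d\lambda$. Let $f\not\equiv0$ be holomorphic near $\B_2$, with $f(0)=0$ and $|f|<1$. Put $V=f^{-1}(0)$.

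Let $D'\subseteq\C^n$ be a compact neighborhood of $0$, diffeomorphic to a ball, which is a regular sublevel set of a strictly plurisubharmonic function $\varrho'$. Put $\omega'=-dd^c\varrho'$. For $j\geq1$, let $g_j$ be a holomorphic function near $D'$ with $g_j(0)=0$. Let $\psi_j$ be a diffeomorphism from an open subset of $\C^n$ onto a neighborhood of $D'$, such that
\[
\psi_j^*\omega'=\omega,\qquad \psi_j(0)=0,\qquad \B_2\subseteq\Int D_j,\quad\text{where } D_j\de\psi_j^{-1}(D').
\]
\end{setting}

\begin{theo}\label{theo:semi}
In Setting \ref{setting}, assume the following.
\begin{enumerate}[label=(\roman*)]
\item\label{item:equi} For every $\rho>0$ there is $\rho'>0$ such that $\psi_j^{-1}(\B_{\rho'})\subseteq\B_\rho$ for all $j\gg1$.
\item\label{item:wind} For every compact $Q\subseteq\B_2\setminus V$ and all $j\gg1$, the function $g_j\circ\psi_j$ has no zeros on $Q$, and $\wind(g_j\circ\psi_j,x)=\wind(f,x)$ for all loops $x$ in $Q$.
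\end{enumerate}
Then for every $k$, we have $c_k(g_j)\geq c_k(f)$ for all $j\gg1$.
\end{theo}

\subsection{The Floer equation}
All almost complex structures on $\C^n$ will be $\omega$-compatible and equal to $\imath$ outside a compact set. They are sections of a bundle with contractible fibers. So they, and families of them, can be extended from neighborhoods of closed subsets.

For a compactly supported $H\colon\C^n\to\R$, define $X_H$ by $\omega(\,\cdot\,,X_H)=dH$. Write $\zeta=e^{s+\imath t}\in\C^*$, with $t\in\R/2\pi\Z$. Let $J_s$ be a smooth family of almost complex structures and $b\colon\R\to[0,1]$ a smooth function. Assume that for $s\ll0$, the family $J_s$ is constant and $b=0$. We study smooth solutions of
\begin{equation}\label{eq:floer}
\d_su+J_s(u)\big(\d_tu-b(s)X_H(u)\big)=0.
\end{equation}
Near $\zeta=0$ this is the equation of a pseudo-holomorphic curve, so it makes sense for $u\colon\C\to\C^n$. We write $\{s\leq s_0\}$ for the disc $\{|\zeta|\leq e^{s_0}\}$, and $u_s$ for the loop $t\mapsto u(e^{s+\imath t})$. Put
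\[
A(s)\de\int u_s^*\lambda,\qquad \bar H(s)\de\int_0^{2\pi}H(u_s(t))\,dt,\qquad E(s_0)\de\int_{\{s\leq s_0\}}\omega(\d_su,J_s\d_su)\,ds\,dt.
\]
For a solution, the last integrand equals $\omega(\d_su,\d_tu)-b\,\d_s(H\circ u)$. Therefore
\begin{equation}\label{eq:energy}
E(s_0)=A(s_0)-b(s_0)\bar H(s_0)+\int_{-\infty}^{s_0}b'(s)\bar H(s)\,ds.
\end{equation}

We use the following standard fact, see \cite[Chapters 4, 8 and Appendix B]{MS}. A sequence of solutions with bounded images and bounded energy, for data varying in a compact family, has a subsequence converging in $\mathcal{C}^\infty_{\mathrm{loc}}$. There is no bubbling, because $\omega$ is exact.

\subsection{Positivity and confinement}

\begin{lema}\label{lem:positivity}
Let $M\subseteq\C^n$ be a compact domain, given near its boundary by $\{F\leq 0\}$, where $0$ is a regular value of $F$. Let $\beta$ be a closed $1$-form near $M$, and let $J$ be an almost complex structure such that $\lambda-\beta=-dF\circ J$ near $\d M$. Let $u$ solve \eqref{eq:floer} on a compact disc or annulus $\Sigma$, with $u(\d\Sigma)\subseteq\Int M$. Assume that $\supp H\subseteq\Int M$, and that $J_s=J$ near $\d M$ at all points of $\Sigma$. Then $\int_{\d\Sigma}u^*\beta\geq0$, and the inequality is strict unless $u(\Sigma)\subseteq M$.
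\end{lema}
\begin{proof}
If $u(\Sigma)\subseteq M$, then the integral vanishes. Otherwise, raise the level of $F$ slightly, so that $u$ is transverse to $\d M$ and the surface $S\de u^{-1}(\C^n\setminus\Int M)$ is still nonempty. On $S$ the map $u$ is pseudo-holomorphic, so
\[
0\leq\int_Su^*\omega=\int_{\d S}u^*\beta-\int_{\d S}u^*(dF\circ J).
\]
If $v$ is a positive tangent vector to $\d S$, then $\imath v$ points into $S$. Hence $dF(J\,du(v))=d(F\circ u)(\imath v)>0$, and so $\int_{\d S}u^*\beta>0$. By Stokes' theorem on $\Sigma\setminus\Int S$, this integral equals $\int_{\d\Sigma}u^*\beta$.
\end{proof}

\begin{lema}\label{lem:zeros}
Let $Q\subseteq\B_2$ be a compact set containing $\supp H$, on which $g_j\circ\psi_j$ has no zeros. Let $u$ solve \eqref{eq:floer} on a compact disc $\Sigma$, with $u(\d\Sigma)\subseteq Q$. Assume that, at all points of $\Sigma$, we have $J_s=\psi_j^*\imath$ on the complement of $Q$ in a neighborhood of $D_j$. Then $u(\Sigma)\subseteq D_j$. The function $h\de g_j\circ\psi_j\circ u$ has finitely many zeros, is holomorphic near them, and the sum of their orders is $\wind(g_j\circ\psi_j,u|_{\d\Sigma})$.
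\end{lema}
\begin{proof}
The form $\beta\de\lambda+\psi_j^*d^c\varrho'$ is closed near the ball $D_j$, hence exact. So $u(\Sigma)\subseteq D_j$ by Lemma \ref{lem:positivity}. The function $h$ has no zeros on $u^{-1}(Q)$, and is holomorphic on its complement. Each component of this complement has nonempty frontier contained in $u^{-1}(Q)$, so $h$ does not vanish identically on it. Now apply the argument principle.
\end{proof}

\begin{lema}\label{lem:small}
Fix $r>0$. Let $\chi\colon\B_r\to\C^n$ be either the inclusion or, if $\B_r\subseteq\Int D'$, the restriction of $\psi_j^{-1}$. There is $a(r)>0$, depending only on $r$, $\omega$ and $\omega'$, with the following property. Assume that $H=0$ on $\chi(\B_r)$, and that $J_s=\chi_*\imath$ on $\chi(\B_r\setminus\B_{r/2})$ for $s\leq s_0$. If $u$ solves \eqref{eq:floer} on $\{s\leq s_0\}$, with $u(0)=0$ and $E(s_0)\leq a(r)$, then
\[
u(\{s\leq s_0-1\})\subseteq\chi(\Int\B_r).
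\]
\end{lema}
\begin{proof}
Over the shell $\{\frac r2<|x|<r\}$, the map $v\de\chi^{-1}\circ u$ is holomorphic. Its Euclidean area there is at most a constant times $E(s_0)$. Put $w=\max(|v|,\frac r2)$ on $u^{-1}(\chi(\B_r))$, and $w=r$ elsewhere. This is a Lipschitz function whose Dirichlet integral obeys a bound of the same form. So if $a(r)$ is small, there is $s_*\in[s_0-1,s_0]$ such that $w$ oscillates by less than $\frac r8$ on the circle $\Gamma=\{s=s_*\}$.

Suppose that $w$ takes the value $r$ on $\{s\leq s_*\}$. Since $v(0)=0$, it takes all values in $[\frac r2,r]$ there. If $w<\frac34r$ on $\Gamma$, pick a point $\zeta_0$ inside $\Gamma$ with $w(\zeta_0)=\frac78r$. Otherwise $w>\frac58r$ on $\Gamma$, and we pick $\zeta_0$ inside $\Gamma$ with $w(\zeta_0)=\frac9{16}r$. In both cases the open ball of radius $\frac r{16}$ about $v(\zeta_0)$ lies in the shell, and $v|_{\{s<s_*\}}$ is proper over it. By Lelong's inequality, the area of $v$ over this ball is at least $\pi(\frac r{16})^2$. For small $a(r)$ this is a contradiction.
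\end{proof}

\section{Holomorphic discs with a pole at infinity}\label{sec:exterior}

This section concerns only $f$ and $\omega$. Fix $k$, and put $N=nk$ and $c=c_k(f)$. We assume $c\geq1$, since otherwise Theorem \ref{theo:semi} asserts nothing. Define a finite surjective map
\[
\Pi\colon\C^N\to\cA_k,\qquad \Pi(y)(\zeta)=\sum_{l=1}^k\big(y_{l,1}^l,\dots,y_{l,n}^l\big)\,\zeta^l .
\]
It satisfies $\Pi(\mu y)(\zeta)=\Pi(y)(\mu\zeta)$ for $\mu\in\C$. Thus $\Pi^{-1}(Z_k(f))$ is an algebraic cone of codimension $c$. Fix a general linear subspace $P\subseteq\C^N$ of dimension $c$. It meets this cone only at $0$, and lies in no coordinate hyperplane. For $p\in P$ write $\gamma_p\de\Pi(p)$. Then $\ord_0(f\circ\gamma_p)\leq k$ for all $p\neq0$.

\begin{definition}
An \emph{exterior disc} is a map $u=\gamma_p+\xi$ on $\{|\zeta|\geq1\}$ such that $A(0)\geq0$. Here $p\in P\setminus\{0\}$, and $\xi$ is smooth on $\{|\zeta|\geq1\}\cup\{\infty\}$ and holomorphic in its interior. The \emph{size} of $u$ is $\tau\de|p|$, and its \emph{center} is $z\de\xi(\infty)$.
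\end{definition}

For $\epsilon>0$ put $Q_\epsilon\de\{\varrho\leq\frac12,\ |f|\geq\epsilon\}$. We measure subsets of the circle by the Lebesgue probability measure. The important part of the next result is \ref{item:away}: most of the boundary of an exterior disc stays away from $V$, wherever its center is.

\begin{prop}\label{prop:exterior}
There are constants $C,\delta,\tau_+>0$, and for each $\tau_-\in(0,\tau_+]$ a number $\epsilon(\tau_-)>0$, such that every exterior disc with $\tau\leq\tau_+$ and $|z|\leq\delta$ satisfies the following.
\begin{enumerate}
\item\label{item:area} $A(0)\leq A(1)\leq C\tau^2$.
\item\label{item:center} The set $\{t:|u_0(t)-z|<\frac12\delta\}$ has measure at least $\frac34$.
\item\label{item:loop} For some $s_1>0$, the loop $u_{s_1}$ lies in $Q_\delta$ and $\wind(f,u_{s_1})\leq k$.
\item\label{item:away} If $\tau\geq\tau_-$, then the set $\{t:u_0(t)\in Q_{\epsilon(\tau_-)}\}$ has measure at least $\frac34$.
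\end{enumerate}
\end{prop}
\begin{proof}
\ref{item:area} Assume $\tau\leq1$. Then the $\mathcal{C}^1$-norm of $\gamma_p$ on $\{|\zeta|\leq3\}$ is $O(\tau)$. Let $\kappa$ be a cut-off function, equal to $1$ near $|\zeta|=1$ and to $0$ for $|\zeta|\geq2$. The map $\kappa\gamma_p+\xi$ extends the loop $u_0$ over the disc $\{|\zeta|\geq1\}\cup\{\infty\}$. The map $\xi$ is holomorphic, and the metric of $\omega$ is uniformly equivalent to the Euclidean one. Hence
\[
0\geq-A(0)=\int_{|\zeta|\geq1}(\kappa\gamma_p+\xi)^*\omega\ \geq\ C_1\int_{|\zeta|\geq1}|d\xi|^2-C_2\tau^2,
\]
where $C_1,C_2>0$ depend only on $\omega$ and $k$. So both $A(0)$ and $\int|d\xi|^2$ are $O(\tau^2)$. The same then holds for the area $A(1)-A(0)\geq0$ of $u$ on $\{0\leq s\leq1\}$. This proves \ref{item:area}.

Write $\xi=z+\sum_{l\geq1}\xi_l\zeta^{-l}$. We have just seen that $\sum l|\xi_l|^2=O(\tau^2)$. Enlarging $C$, we get
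\begin{equation}\label{eq:fourier}
\frac1{2\pi}\int_0^{2\pi}|u_0(t)-z|^2dt\leq C\tau^2,\qquad\text{and}\qquad|\xi(\zeta)-z|\leq C\tau\quad\text{for }|\zeta|\geq2.
\end{equation}

We now choose $\delta$ and $\tau_+$. Let $q\in P$ be a unit vector. For small $r\in(0,1]$, the arc $\gamma_q$ maps $\{|\zeta|\leq2r\}$ into $\Int\B_{1/4}$, and $0$ is the only zero of $f\circ\gamma_q$ in $\{|\zeta|\leq r\}$. So $f$ winds at most $k$ times along $t\mapsto\gamma_q(re^{\imath t})$, and along all nearby loops. By compactness of the unit sphere of $P$, there are $r_0>0$ and $\delta\in(0,\frac1{16}]$ such that each unit $q$ admits $r\in[r_0,1]$ with the following two properties.
\begin{itemize}
\item The arc $\gamma_q$ maps $\{|\zeta|\leq2r\}$ into $\B_{1/4}$.
\item Every loop within distance $2\delta$ of $t\mapsto\gamma_q(re^{\imath t})$ lies in $\{|f|\geq\delta\}$, and $f$ winds at most $k$ times along it.
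\end{itemize}
Choose $\tau_+\leq\frac12r_0$ such that $C\tau_+\leq\delta$ and $C\tau_+^2\leq\frac1{16}\delta^2$.

\ref{item:center} This follows from \eqref{eq:fourier} and Chebyshev's inequality.

\ref{item:loop} Let $r$ correspond to $q=p/\tau$. Put $s_1=\log(r/\tau)\geq\log2$ and $s_2=s_1+\log2$. We have $\gamma_p(\zeta)=\gamma_q(\tau\zeta)$, and $|\xi|\leq2\delta$ for $|\zeta|\geq2$. So both loops $u_{s_1}$, $u_{s_2}$ lie in $\B_{1/2}\subseteq\{\varrho\leq\frac12\}$, and $u_{s_1}$ has the required properties.

\ref{item:away} For $K>0$ define
\[
G\de\max\{\log|f|,\ K(\varrho-1)\}\ \text{ on }\{\varrho\leq1\},\qquad G\de K(\varrho-1)\ \text{ on }\{\varrho\geq1\}.
\]
Since $|f|<1$, this is a continuous plurisubharmonic function on $\C^n$. So the mean value $m(s)$ of $G\circ u_s$ is a convex function of $s\geq0$. By the proof of \ref{item:loop} we have $m(s_1)\geq\log\delta$ and $m(s_2)\leq0$. Convexity gives
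\[
m(0)\geq\frac{s_2}{\log2}\log\delta\geq-\Lambda,\qquad\text{where }\Lambda\de|\log\delta|\cdot\log_2(2/\tau_-).
\]
The number $\Lambda$ does not depend on $K$.

By \eqref{eq:fourier}, the mean value of $\varrho\circ u_0$ is at most $4(\delta^2+C\tau^2)\leq\frac1{32}$. In particular, $\varrho\circ u_0>\frac12$ only on a set of measure at most $\frac1{16}$. Let $\theta$ be the measure of the set where $\varrho\circ u_0\leq\frac12$ and $|f\circ u_0|<e^{-K/2}$. On this set $G\circ u_0\leq-\frac12K$, and everywhere $G\leq K\varrho$. Hence
\[
-\Lambda\leq m(0)\leq-\tfrac12K\theta+\tfrac1{32}K .
\]
For $K=16\Lambda$ we get $\theta\leq\frac3{16}$. So \ref{item:away} holds with $\epsilon(\tau_-)=e^{-8\Lambda}$.
\end{proof}

\section{Floer planes with prescribed poles and jets}\label{sec:planes}

We keep the notation of Section \ref{sec:exterior}, and assume conditions \ref{item:equi} and \ref{item:wind} of Theorem \ref{theo:semi}. After fixing the data of the Floer equation, we state the main result of this section, Proposition \ref{prop:exists}.

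\subsection{Choice of the data}\label{sec:data}
The order of the choices matters. In particular, the Hamiltonian is fixed before the index $j$.

\subsubsection*{The constants} Put $\epsilon_+=\epsilon(\tau_+)$. Choose $\rho>0$ such that $5\rho<\frac12\delta$ and $|f|<\epsilon_+$ on $\B_{5\rho}$. Take $\rho'$ from condition \ref{item:equi}, so small that $\B_{\rho'}\subseteq\Int D'$. Fix $a>0$ which is smaller than the numbers $a(4\rho)$ and $a(\rho')$ of Lemma \ref{lem:small}, and smaller than $\int_{\{s\leq1\}}\gamma_p^*\omega$ for all $p\in P$ with $|p|=\tau_+$. Choose $\tau_-\in(0,\tau_+)$ with $C\tau_-^2<a$. Put
\[
\epsilon\de\min\{\epsilon(\tau_-),\epsilon_+,\delta\},\qquad\eta\de C\tau_+^2.
\]

\subsubsection*{The complement of the tube} Put $K=4\log(1/\epsilon)$. On $\B_2\setminus V$ consider
\[
F\de\varrho-\alpha-K^{-1}\log|f|,\qquad M\de\{F\leq0\},
\]
where $\alpha\in(\frac34,1)$ is chosen so that $0$ is a regular value of $F$. Then $M$ is a compact domain in $\Int\B_2\setminus V$, and $Q_\epsilon\subseteq\Int M$. Moreover,
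\begin{equation}\label{eq:beta}
-d^cF=\lambda-K^{-1}\,d\arg f .
\end{equation}
Fix a compact neighborhood $M^+$ of $M$ in $\Int\B_2\setminus V$.

\subsubsection*{The Hamiltonian} Fix a smooth function $H\colon\C^n\to[0,\eta]$ such that
\[
\supp H\subseteq\Int M\setminus\B_{4\rho},\qquad H=\eta\ \text{ on }Q_\epsilon\setminus\B_{5\rho}.
\]
Choose $\Delta\in(0,1)$ such that $\max|dH|\cdot(2\pi\Delta\eta)^{1/2}\leq\eta$, where the norm comes from the K\"ahler metric. For $R\geq10$, take a function $b$ which is supported in $[-R-2,0]$, increases on $[-R-2,-R-1]$, equals $1$ on $[-R-1,-\Delta]$, and decreases on $[-\Delta,0]$.

\subsubsection*{The index} Take any $j$ so large that \ref{item:equi} holds for $\rho,\rho'$, and \ref{item:wind} holds for $Q=M^+$. From now on we write $\psi,g,D$ for $\psi_j,g_j,D_j$.

\subsubsection*{The almost complex structures} Let $J'$ be an almost complex structure equal to $\psi^*\imath$ near $D$. Let $J''$ be one which equals $\imath$ near $M$, and $J'$ outside $M^+$. Fix a path from $J'$ to $J''$ through structures equal to $J'$ outside $M^+$. Fix a path from $J''$ to $\imath$ through structures equal to $\imath$ near $M$. Put
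\begin{equation}\label{eq:J}
J_s=J'\ \text{ for }s\leq-R+1,\qquad J_s=J''\ \text{ for }-R+2\leq s\leq-3,\qquad J_s=\imath\ \text{ for }s\geq-2,
\end{equation}
and let $J_s$ follow the two fixed paths on the two remaining intervals.

\begin{prop}\label{prop:exists}
Suppose that $c_k(g)<c$. Then for every $R\geq10$, equation \eqref{eq:floer} has a solution $u\colon\C\to\C^n$ such that
\begin{enumerate}
\item $u(0)=0$, and the $k$-jet of $\psi\circ u$ at $0$ lies in $Z_k(g)$;
\item $u|_{\{s\geq0\}}$ is an exterior disc with $\tau\leq\tau_+$ and $|z|\leq\delta$;
\item $E(0)\leq\eta$, and $A(s)-\bar H(s)\geq a$ for all $s\in[-R,-1]$.
\end{enumerate}
The image of $u$ lies in a compact set independent of $R$.
\end{prop}

We prove it by deforming the problem, for fixed $R$, to one which is solved by B\'ezout's theorem.

\subsection{A family of equations}
Since $c_k(g)<c$, the projectivization of the cone $\Pi^{-1}(Z_k(g))$ contains an irreducible subvariety of dimension $N-c$. Let $Y\to\P^{N-1}$ be a resolution of that subvariety. Let $L$ be the total space of the pullback of $\mathcal{O}(-1)$ to $Y$. It is a complex manifold of dimension $N-c+1$. The tautological map $\iota\colon L\to\C^N$ is proper, and $\Pi(\iota(L))\subseteq Z_k(g)$.

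For a parameter $\sigma\in[0,1]$ we make three deformations.

First, choose a smooth path $T_\sigma$ in $\mathrm{GL}_N(\C)$ from the identity to a general element.

Second, for a map $u$ with $u(0)=0$, put
\[
\mathrm{jet}_\sigma(u)\de\sum_{l=1}^k\frac{\zeta^l}{l!}\cdot\frac{\d^l}{\d\zeta^l}\Big((1-\sigma)\,\psi\circ u+\sigma u\Big)(0)\ \in\cA_k .
\]

Third, choose a smooth homotopy $J^\sigma_s$ from the family \eqref{eq:J} to the constant family $\imath$. We require that $J^\sigma_s=\imath$ for $s\geq-2$ and outside a fixed compact set. For $s\leq-R$ we require that $J_s^\sigma$ is independent of $s$, and that for each $\sigma$
\begin{equation}\label{eq:barrier}
J^\sigma_s=J'\ \text{ on }\B_\rho\qquad\text{or}\qquad J^\sigma_s=\imath\ \text{ outside }\B_{2\rho}.
\end{equation}
To achieve \eqref{eq:barrier}, pass through a structure which satisfies both conditions.

Fix an integer $l\geq k+3$. Let $\cB$ be the Hilbert space of maps $\xi\colon\P^1\to\C^n$ of Sobolev class $W^{l,2}$ with $\xi(0)=0$. Let $\cS$ be the set of those $(\sigma,p,\xi,y)\in[0,1]\times P\times\cB\times L$ such that
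\begin{equation}\label{eq:open}
0<|p|<\tau_+,\qquad|\xi(\infty)|<\delta,
\end{equation}
and such that $u\de\gamma_p+\xi$ solves \eqref{eq:floer} for $J^\sigma_s$ and satisfies
\begin{gather}
(1-\sigma)E(-R)+\sigma E(1)=a,\label{eq:cut}\\
\mathrm{jet}_\sigma(u)=\Pi(T_\sigma\iota(y)).\label{eq:jet}
\end{gather}
Such a map $u$ is smooth, by elliptic regularity. The circle acts by $(p,\xi(\zeta),y)\mapsto(\mu p,\xi(\mu\zeta),\mu y)$, which replaces $u(\zeta)$ with $u(\mu\zeta)$. All our equations are equivariant. The action is free, because $p\neq0$.

\begin{lema}\label{lem:compact}
The set $\cS$ is compact. A point of $\cS$ with $\sigma=0$ gives a solution as in Proposition \ref{prop:exists}.
\end{lema}
\begin{proof}
Consider a solution of the above equations with $0<|p|\leq\tau_+$ and $|\xi(\infty)|\leq\delta$. By \eqref{eq:cut}, we have $E(-R)\leq a\leq E(1)$. Condition \eqref{eq:barrier} lets us apply Lemma \ref{lem:small}, with $\chi=\psi^{-1}$ and $r=\rho'$, or with the inclusion and $r=4\rho$. Thus $u$ maps $\{s\leq-R-1\}$ into $\B_{4\rho}$. So $\bar H=0$ wherever $b'>0$, and \eqref{eq:energy} becomes
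\begin{equation}\label{eq:energy2}
A(s)-\bar H(s)=E(s)\ \text{ for }s\in[-R,-\Delta],\qquad A(s)=E(s)+\int_{-\Delta}^0|b'|\,\bar H\ \text{ for }s\geq0.
\end{equation}
In particular $A(0)\geq0$, so $u|_{\{s\geq0\}}$ is an exterior disc. By Proposition \ref{prop:exterior}\ref{item:area},
\begin{equation}\label{eq:bounds}
a\leq E(1)\leq A(1)\leq C\tau^2\leq\eta .
\end{equation}
Hence $\tau>\tau_-$.

We claim that the inequalities \eqref{eq:open} are strict. If $\tau=\tau_+$, then by Proposition \ref{prop:exterior}\ref{item:away} three quarters of the loop $u_0$ lie in $Q_{\epsilon_+}\subseteq Q_\epsilon\setminus\B_{5\rho}$. If $|z|=\delta$, then by Proposition \ref{prop:exterior}\ref{item:center},\ref{item:away} one half of it lies in $Q_\epsilon\setminus\B_{\delta/2}$. In both cases $\bar H(0)\geq\pi\eta$. For $s\in[-\Delta,0]$, the Cauchy--Schwarz inequality gives
\[
|\bar H(s)-\bar H(0)|\leq\max|dH|\cdot\big(2\pi\Delta E(0)\big)^{1/2}\leq\eta .
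\]
Now \eqref{eq:energy2} yields $A(1)\geq(\pi-1)\eta$. This contradicts \eqref{eq:bounds}, and proves the claim.

By \eqref{eq:fourier}, the map $\xi$ is uniformly bounded on $\{|\zeta|\geq2\}$. Outside a compact subset of $\C^n$ we have $J^\sigma_s=\imath$ and $H=0$. So the maximum principle bounds $u$ uniformly on $\{s\leq1\}$. For $\sigma=0$ this bound is independent of $R$. The energy is bounded by \eqref{eq:bounds}. Therefore every sequence in $\cS$ has a subsequence along which $(\sigma,p,\xi)$ converges smoothly. By \eqref{eq:jet} and properness of $\Pi$ and $\iota$, we may assume that $y$ converges, too. The limit has $|p|\geq\tau_-$, so it lies in $\cS$ by the claim.

Finally, let $\sigma=0$. Then $\psi\circ u$ is holomorphic near $0$, and \eqref{eq:jet} says that its $k$-jet lies in $Z_k(g)$. Moreover $E(-R)=a$. The remaining assertions follow from \eqref{eq:energy2} and \eqref{eq:bounds}.
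\end{proof}

\subsection{Counting the solutions}

\begin{lema}\label{lem:model}
The points of $\cS$ with $\sigma=1$ are exactly the points $(1,p,0,y)$ such that
\[
\gamma_p=\Pi(T_1\iota(y))\qquad\text{and}\qquad\int_{\{s\leq1\}}\gamma_p^*\omega=a .
\]
For all of them, $\gamma_p$ maps $\{s\leq0\}$ into $\Int\B_{4\rho}$. The first equation cuts out transversally a nonempty finite union of $\C^*$-orbits in $(P\setminus\{0\})\times L$. The second one cuts out transversally one circle in each orbit.
\end{lema}
\begin{proof}
For $\sigma=1$ we have $J_s^\sigma=\imath$ and $E(1)=a$. By Lemma \ref{lem:small}, $u$ maps $\{s\leq0\}$ into $\Int\B_{4\rho}$, where $H=0$. Hence $u$ is holomorphic on $\C$, so $\xi$ is holomorphic on $\P^1$, and $\xi=0$. Conversely, let $\gamma_p$ have area $a$ on $\{s\leq1\}$. Lemma \ref{lem:small}, applied with the zero Hamiltonian, gives the same inclusion. So $\gamma_p$ solves \eqref{eq:floer}.

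The area of $\gamma_{\mu p}$ on $\{s\leq1\}$ is the area of $\gamma_p$ on $\{|\zeta|\leq e|\mu|\}$. It has positive derivative in $|\mu|$, and runs from $0$ to $\infty$. This proves the last assertion. It also shows, by the choice of $a$, that the second equation forces $0<|p|<\tau_+$.

The map $\Pi$ is the quotient by a finite group $\Gamma$ of diagonal matrices. It is a local biholomorphism off the coordinate hyperplanes. The linear subspaces $\P(\theta P)\subseteq\P^{N-1}$, for $\theta\in\Gamma$, have dimension $c-1$, which is complementary to $\dim Y$. So the translate of $Y\to\P^{N-1}$ by $T_1$ meets each of them. Since $T_1$ is general, Kleiman's theorem \cite{Kleiman} shows that it meets them transversally and off the coordinate hyperplanes. This proves the assertion about the first equation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exists}]
By Lemma \ref{lem:compact}, it suffices to find a point of $\cS$ with $\sigma=0$. Rotation does not act smoothly on $\cB$, so we first reduce to finite dimensions.

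Write \eqref{eq:floer} as $\cF(\sigma,p,\xi)\de(du-bX_H\,dt)^{0,1}=0$. On $\{s\geq0\}$ we have $\cF=\bar\d\xi$. Thus $\cF$ is a smooth section, over $[0,1]\times P\times\cB$, of the Hilbert bundle of $(0,1)$-forms of class $W^{l-1,2}$ on $\P^1$. Its linearization $D_\xi\cF$ is a real Cauchy--Riemann operator on a trivial bundle of rank $n$ over $\P^1$, restricted to the sections vanishing at $0$. So it is Fredholm of index $0$, see \cite[Appendix C]{MS}.

Smooth $\C^n$-valued $1$-forms on $\P^1$ whose rotations span a finite-dimensional space are dense. The set $\cS$ is compact. So there is a finite-dimensional rotation-invariant space $W$ of such forms whose $(0,1)$-parts span the cokernel of $D_\xi\cF$ at every point of $\cS$. Let $\cN$ be the set of all $(\sigma,p,\xi,w)$ with $w\in W$ such that \eqref{eq:open} holds, $\cF(\sigma,p,\xi)=w^{0,1}$, and this equation is transverse in the variables $(\xi,w)$.

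Then $\cN$ is a manifold of dimension $1+2c+\dim W$, with boundary over $\sigma\in\{0,1\}$. It is oriented by a trivialization of the determinant line of $D_\xi\cF$ over the contractible space $[0,1]\times P\times\cB$. The circle acts on $\cN$ freely, continuously and by diffeomorphisms. Hence it acts smoothly \cite{Montgomery}.

The equations $w=0$, \eqref{eq:cut} and \eqref{eq:jet} define a section of an oriented vector bundle of rank $\dim W+1+2N$ over the oriented manifold $(\cN\times L)/\Sone$. The dimension of this manifold is
\[
(1+2c+\dim W)+2(N-c+1)-1=\dim W+2+2N .
\]
The zero set of the section is the compact set $\cS/\Sone$. So the algebraic numbers of zeros over $\sigma=0$ and over $\sigma=1$ are equal.

Consider the points with $\sigma=1$, $\xi=0$, $w=0$ and $\gamma_p(\{s\leq0\})\subseteq\Int\B_{4\rho}$. They form a connected set, on which $D_\xi\cF$ is the isomorphism $\bar\d$. Near this set, $(p,w)$ are coordinates on $\d\cN$, all with the same orientation. By Lemma \ref{lem:model}, the zeros over $\sigma=1$ lie over this set, they are transverse, and there is at least one. Each is a level set of the area on a $\C^*$-orbit cut out by a holomorphic equation, and the area increases with $|\mu|$. So all of them have the same sign. Therefore the algebraic number of zeros over $\sigma=0$ is nonzero.
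\end{proof}

\section{Semicontinuity: proof of Theorem \ref{theo:semi}}\label{sec:semi}

Make the choices of Section \ref{sec:data}, and suppose that $c_k(g)<c_k(f)$. For each $R$, let $u$ be the solution given by Proposition \ref{prop:exists}.

\begin{lema}\label{lem:neck}
If $R$ is large, there is $s_*\in[-R+2,-3]$ such that the loop $u_{s_*}$ lies in $\Int M$.
\end{lema}
\begin{proof}
Suppose that this fails along a sequence $R\to\infty$. Since $E(0)\leq\eta$, there are intervals $[s_R-1,s_R+1]\subseteq[-R+2,-3]$ on which the energy tends to zero. On them $J_s=J''$ and $b=1$, and the images are uniformly bounded. After translation in $s$, a subsequence converges to a solution independent of $s$. That is, $u_{s_R}$ converges smoothly to a $2\pi$-periodic orbit $x$ of $X_H$. By Proposition \ref{prop:exists}(c),
\[
\int x^*\lambda-\int_0^{2\pi}H(x(t))\,dt\geq a>0 .
\]
As $H\geq0$, the orbit $x$ is not constant. So it lies in $\supp H\subseteq\Int M$. Then $u_{s_R}$ lies in $\Int M$ for large $R$ in the subsequence, a contradiction.
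\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:semi}]
Fix $R$ and $s_*$ as in Lemma \ref{lem:neck}. By Proposition \ref{prop:exterior}\ref{item:loop}, there is $s_1>0$ such that $u_{s_1}$ lies in $Q_\delta\subseteq\Int M$ and $\wind(f,u_{s_1})\leq k$. For all $s\geq s_*$ we have $J_s=\imath$ near $M$. By \eqref{eq:beta}, Lemma \ref{lem:positivity} applies to the annulus $\{s_*\leq s\leq s_1\}$, with $\beta=K^{-1}d\arg f$. It gives
\[
\wind(f,u_{s_*})\leq\wind(f,u_{s_1})\leq k .
\]

For all $s\leq s_*$ we have $J_s=J'$ outside $M^+$. So Lemma \ref{lem:zeros} applies to the disc $\{s\leq s_*\}$, with $Q=M^+$. By Proposition \ref{prop:exists}(a), the function $g\circ\psi\circ u$ vanishes at $\zeta=0$ to order greater than $k$. Hence
\[
\wind(g\circ\psi,u_{s_*})\geq k+1 .
\]
The loop $u_{s_*}$ lies in $M^+$, so the two winding numbers are equal by condition \ref{item:wind}. This contradiction proves that $c_k(g_j)\geq c_k(f)$ for every sufficiently large $j$.
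\end{proof}

\begin{example}
Condition \ref{item:equi} cannot be dropped. Let $\omega=\omega'$ be the standard form on $\C^2$, and take $f=x_2$, $g_j=x_1x_2$ and $D'=\B_{10}$. Let $\Theta_j$ be a Hamiltonian diffeomorphism which maps $0$ to $q=(3,0)$ and is supported in the $\frac1j$-neighborhood of the segment $[0,q]$. Put $\psi_j=\Theta_j-q$. Outside that neighborhood, $g_j\circ\psi_j=(x_1-3)x_2$. So condition \ref{item:wind} holds, but $\nu(g_j)>\nu(f)$.
\end{example}

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof}

We begin by placing the data of Theorem \ref{theo:main} in Setting \ref{setting}. After a linear change of coordinates, the K\"ahler form on the source has a potential $|x|^2+O(|x|^3)$. Cut off the error term outside a small ball $U$. This gives a function $\varrho$ as in Setting \ref{setting}, without changing the form on $U$. Shrinking $U$, we get symplectic embeddings $\psi_j$ of $U$ which converge uniformly to $\Phi$.

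The form on the target has a potential $\varrho'$ with a nondegenerate minimum at $0$. Choose a small sublevel set $D'\subseteq\Phi(\Int U)$ near which $g$ is defined. By degree theory, for $j\gg1$ the image of $\psi_j$ contains a fixed neighborhood of $D'$, and $\psi_j^{-1}\to\Phi^{-1}$ uniformly there, cf.\ \cite[Section 1]{BO}. In particular, $\Phi^{-1}$ is a symplectic homeomorphism, too. Composing $\psi_j$ with Hamiltonian diffeomorphisms which tend to the identity, we arrange that $\psi_j(0)=0$.

Finally, choose a closed ball about $0$ near which $f$ is defined and reduced, and whose image under $\Phi$ lies in $\Int D'$. Dilate it to $\B_2$. Multiply both symplectic forms by the same constant, and $f$ by another one. We are now in Setting \ref{setting}, with $g_j=g$. Condition \ref{item:equi} of Theorem \ref{theo:semi} holds, because $\psi_j^{-1}\to\Phi^{-1}$. Condition \ref{item:wind} rests on the following lemma.

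\begin{lema}\label{lem:sign}
For every loop $x$ in $\B_2\setminus V$ we have $\wind(g\circ\Phi,x)=\wind(f,x)$.
\end{lema}
\begin{proof}
The points $q\in V\cap\Int\B_2$ such that $V$ is smooth at $q$ and $V(g)$ is smooth at $\Phi(q)$ are dense in $V$. So $H_1(\B_2\setminus V;\Z)$ is generated by small positive meridians $x$ about such points. For them $\wind(f,x)=1$. The map $\Phi$ identifies the first homology groups of the complements near $q$ and near $\Phi(q)$, which are both $\Z$. Hence $\wind(g\circ\Phi,x)=\pm1$. We must exclude the sign $-1$.

Put $\omega_0=-dd^c|y|^2$. By Moser's argument, there is a compactly supported symplectomorphism $\Theta\colon(\C^n,\omega_0)\to(\C^n,\omega)$. Composing it with a Hamiltonian diffeomorphism, we may assume that $\Theta(0)=q$, and that $d\Theta_0$ is complex linear and maps $\{y_1=0\}$ to $T_qV$. For small $r$, the torus
\[
Q\de\Theta(\{|y_1|=\dots=|y_n|=r\})
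\]
lies in $\B_2\setminus V$, and its first circle factor is a positive meridian $x$. Take $j$ so large that $|g\circ\psi_j-g\circ\Phi|<|g\circ\Phi|$ on $Q$. Let $J'$ be an almost complex structure equal to $\psi_j^*\imath$ near $D_j$.

There is a $J'$-holomorphic disc with boundary on $Q$ in the class of $x$. This is Gromov's classical argument \cite{Gromov}. For $\Theta_*\imath$ there is exactly one such disc through a given point of $Q$, and it is regular. The class has the minimal positive area, so there is no bubbling, and the count modulo $2$ does not depend on the almost complex structure. By Lemma \ref{lem:zeros} with $H=0$, we get $\wind(g\circ\Phi,x)=\wind(g\circ\psi_j,x)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
On a compact subset of $\B_2\setminus V$ we have $|g\circ\psi_j-g\circ\Phi|<|g\circ\Phi|$ for $j\gg1$. So condition \ref{item:wind} of Theorem \ref{theo:semi} follows from Lemma \ref{lem:sign}. We conclude that $c_k(g)\geq c_k(f)$ for all $k$. The same argument for $\Phi^{-1}$ gives the opposite inequality. The equality $\nu(f)=\nu(g)$ follows from \eqref{eq:mult}.
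\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lct}]
The arcs centered at $0$ along which $f$ has order at least $k+1$ form a set of codimension $n+c_k(f)$ in the arc space of $\C^n$. So by \cite[Theorem 2.6]{EMY}, for all $q,m\geq0$,
\[
\mld(0;\C^n,qV(f))\geq m\iff n+c_k(f)\geq q(k+1)+m\ \text{ for all }k\geq0 .
\]
A negative minimal log discrepancy equals $-\infty$, so this proves (b). The pair $(\C^n,qV(f))$ is log canonical near $0$ exactly when its minimal log discrepancy at $0$ is nonnegative, which gives (a).

In (c) the hypersurfaces are normal. By inversion of adjunction \cite[Theorem 0.1]{EMY}, we have $\mld(0;V(f))=\mld(0;\C^n,V(f))$, and likewise for $g$. An isolated singularity is canonical if this number is at least $1$, and terminal if it is greater than $1$. For hypersurfaces, canonical and rational singularities coincide \cite[Corollary 5.24]{KM}.
\end{proof}

\begin{remark}
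Reducedness was used only in Lemma \ref{lem:sign}. The same proof applies to arbitrary $f$ and $g$, provided that they vanish to the same order along the components which correspond under $\Phi$. Theorem \ref{theo:main} is local. So a symplectic homeomorphism of K\"ahler manifolds which carries one effective divisor onto another preserves its multiplicity, and the dimensions of its jet schemes, over every point.
\end{remark}

We end with an example showing that the equivalence in Theorem \ref{theo:main} is much coarser than the analytic one.

\begin{example}
Let $f$ and $g$ be homogeneous polynomials of the same degree with isolated singularities. Their zero sets in $\P^{n-1}$ are isotopic through smooth complex hypersurfaces. So they are related by a Hamiltonian isotopy \cite[Proposition 4]{Auroux}. Lift its Hamiltonian to an $\Sone$-invariant function on $\C^n\setminus\{0\}$, homogeneous of degree two. The flow of this function preserves $|x|$, so it extends to a homeomorphism of $\C^n$ which maps $V(f)$ onto $V(g)$. Cutting off the Hamiltonian by functions of $|x|$ in smaller and smaller balls shows that this homeomorphism is symplectic.
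\end{example}

\end{document}
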